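\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cost}{\mathsf{Cost}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\bid}{\mathsf{bid}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\load}{\mathsf{load}}

\title{An Integrality Gap of at Most $12/5$ for $k$-median,\\ with Applications to Online Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms that learn a $k$-median solution from a sequence of instances typically maintain a fractional solution and round it to $k$ centers before each instance arrives. The best possible loss of this step is the integrality gap of the natural linear program for $k$-median. Since 2003, this gap has been known only to lie between $2$ and $3$. In this paper, we show that it is at most $12/5$. The proof gives a deterministic combinatorial algorithm that opens at most $k$ centers, has cost at most $12/5+\eps$ times the value of the linear program, and runs in time polynomial in the input size and $1/\eps$. The algorithm keeps its centers in a first-in first-out queue while slowly raising the price of a center. As applications, we obtain better online rounding algorithms, and a $12/5$-competitive learning algorithm for known metric spaces whose regret depends only logarithmically on the number of points.
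\end{abstract}

\section{Introduction}\label{sec:intro}

Online learning offers a natural way to use past instances of an optimization problem to prepare for the next one. Hebbar, Ge, Kumar, and Panigrahi~\cite{HGKP} recently proposed this as a model for learning-augmented algorithms, and developed it for $k$-median clustering. In each round, the algorithm commits to $k$ centers and then sees the points that it must serve. Its aim is to compete with the best fixed set of $k$ centers in hindsight.

Their algorithm, like the earlier one of Fotakis, Piliouras, and Skoulakis~\cite{FPS}, learns a \emph{fractional} solution and then \emph{rounds} it. When the metric space is known, the learning step contributes only sublinear regret, so the entire competitive ratio comes from rounding. Since the next instance is unknown, the rounding must be good for every point in expectation. By the minimax theorem, the best such guarantee is exactly the integrality gap of the natural linear program (LP) for $k$-median. This brings us to a basic question in approximation algorithms:

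\begin{quote}
\emph{How much better than $k$ integral centers can $k$ fractional centers be?}
\end{quote}

A simple example shows that the gap is at least $2$. Charikar, Guha, Tardos, and Shmoys~\cite{CGTS} proved that it is a constant, and Archer, Rajagopalan, and Shmoys~\cite{ARS} proved in 2003 that it is at most $3$, using an exponential-time algorithm. To our knowledge, that bound has not been improved, and the best polynomial-time rounding loses a factor of $3.25$~\cite{CL}.

In the meantime, the approximability of $k$-median has advanced greatly, reaching $2+\eps$~\cite{CGLSS,BGHLWW} and, in a recent preprint, the optimal $1+2/e+\eps$~\cite{OAI}. These results do not bound the gap. They first open \emph{more} than $k$ centers, and then remove the surplus by guessing part of an optimal integral solution. The comparison with the LP is lost in that step, and necessarily so for any ratio below $2$. In this paper, we meet the budget of $k$ centers exactly while keeping the comparison with the LP, and show that the gap is at most $12/5$.

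\subsection{Our Contributions}

\textbf{Problem Model and Definition.}
An instance consists of a metric $d$ on a set $X=C\cup F$ of $n$ points, a weight $w_j\ge0$ for each \emph{client} $j\in C$, and an integer $1\le k\le|F|$. The set $F$ of \emph{facilities} may overlap $C$. We write $W=\sum_jw_j$ for the total weight, $\Delta$ for the diameter, and $a^+=\max(a,0)$. A set $Y\subseteq F$ of centers has cost $\Cost(Y)=\sum_jw_j\,d(j,Y)$, where $d(j,\varnothing)=\infty$.

A \emph{fractional solution} is a vector $y\in\R_{\ge0}^F$ with $\sum_iy_i=k$. It serves a point $j$ at cost
\[
D(y,j):=\min\Big\{\sum_{i\in F}x_i\,d(i,j)\;:\;0\le x_i\le y_i,\ \sum_{i\in F}x_i=1\Big\}.
\]
The value of the natural LP is $\LP:=\min_y\sum_jw_jD(y,j)$.

\smallskip
\textbf{Our Results.}
Our main result is the following.

\begin{theorem}\label{thm:main}
Every instance has a set $Y\subseteq F$ with $|Y|\le k$ and
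\[
\Cost(Y)\le\tfrac{12}{5}\cdot\LP .
\]
Moreover, for $\eps\in(0,\frac12]$, a deterministic algorithm finds at most $k$ centers of cost at most $\frac{12}5\LP+\eps W\Delta$, in time polynomial in the input size and $1/\eps$. For unit weights, cost at most $(\frac{12}5+\eps)\LP$ can be achieved within such a time bound.
\end{theorem}

Next, we obtain rounding algorithms that do not need to know the clients. The randomized rounding in~\cite{HGKP} loses a factor of $8$ on points that have been revealed, and $17$ on the others. We improve these factors to $2.4$ and $5.8$.

\begin{theorem}\label{thm:rounding}
Let $S$ be a finite subset of a metric space $\mathcal M$, with $|S|\ge k$ and diameter $\Delta$, and let $y$ be a fractional solution on $S$. The following distributions over sets $Y\subseteq S$ of size at most $k$ depend only on $y$ and the distances within $S$ (and, in (a), on $\eps$).
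\begin{enumerate}
\item[(a)] In time polynomial in the input size and $1/\eps$, one can compute a distribution with $\E[d(x,Y)]\le\frac{12}5D(y,x)+\eps\Delta$ for all $x\in S$, and $\E[d(x,Y)]\le\frac{29}5D(y,x)+\eps\Delta$ for all $x\in\mathcal M$.
\item[(b)] There exists a distribution with $\E[d(x,Y)]\le\frac{12}5D(y,x)$ for all $x\in\mathcal M$.
\end{enumerate}
\end{theorem}

Finally, for a known metric space, this gives an efficient learning algorithm with competitive ratio $12/5$ and regret $O(k^2\Delta\sqrt{T\log n})$ over $T$ rounds (Theorem~\ref{thm:online}).

\smallskip
\textbf{Our Techniques.}
We use Lagrangian relaxation: each center has a price $f$, which is paid by the bids of clients. The standard obstacle is that a tiny change in $f$ can change the number of centers by a lot, so that no price yields exactly $k$ centers. We address this in three steps.
\begin{itemize}
\item[-] First, we keep the centers in a queue. A center may join at the back if the bids for it cover the price. Deleting the center at the front can only increase the bids for the later ones, so they remain paid for. We can therefore pass from one price to the next by deleting one center at a time and refilling the queue. Its length never drops by more than one, and so it cannot skip $k$.
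\item[-] The drawback is that the centers arrive in an arbitrary order, whereas the known greedy analyses need a specific order. To compensate, we give each client a \emph{cap}, which limits its bids. The caps are an approximate fixed point, chosen so that any queue that cannot be extended serves every client within its cap.
\item[-] The last step is a dual-fitting analysis that works for every order. For a fixed facility, we follow its distance to the centers along the queue. Each center supplies one inequality, which we weight according to how much that center reduces this distance. Dual feasibility then follows from two scalar inequalities.
\end{itemize}

\subsection{Related Work}

The closest work is that of Archer, Rajagopalan, and Shmoys~\cite{ARS}. They run the primal-dual algorithm of Jain and Vazirani~\cite{JV} with a \emph{maximum} independent set of facilities, whose size changes by at most one at a time after a perturbation. We take from them the idea of reaching $k$ by such unit steps. Ahmadian, Norouzi-Fard, Svensson, and Ward~\cite{ANSW} obtained polynomial-time algorithms for $k$-means and Euclidean $k$-median by raising prices slowly and allowing centers to be slightly underpaid, and we do the same. Both papers rely on the analysis of~\cite{JV}, which loses a factor of $3$ for $k$-median in general metrics.

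Dual fitting with bids from already connected clients is due to Jain, Mahdian, Markakis, Saberi, and Vazirani~\cite{JMMSV}. Our bids are related to those of Cohen-Addad, Grandoni, Lee, Schwiegelshohn, and Svensson~\cite{CGLSS}, who walk between executions of a greedy algorithm at the expense of $O(\log n/\eps^2)$ extra centers. More general bids appear in~\cite{Buhai}. Our caps are a self-consistent variant of the radii of Mettu and Plaxton~\cite{MP}.

Li and Svensson~\cite{LS} showed that a constant number of extra centers can be removed by enumeration. With such extra centers, the LP can be rounded at a loss below $2$~\cite{Byrka2,OAI}. Our contribution concerns the exact budget, and does not improve the approximation ratio against the integral optimum.

On the learning side, the algorithms of~\cite{FPS,HGKP} use versions of the rounding of Charikar and Li~\cite{CL}. For a known metric space, the reduction of Kakade, Kalai, and Ligett~\cite{KKL} transfers any offline approximation ratio to the online setting, but its regret is polynomial in $n$. The passage from an LP-relative algorithm to a distribution that is good for every client follows the idea of metarounding~\cite{CV}.

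\smallskip
\textbf{Outline of the paper.}
Section~\ref{sec:queue} describes the algorithm, Section~\ref{sec:dual} bounds its cost, and Section~\ref{sec:online} gives the online application. The appendix contains the deferred proofs, the final bounds, and the known lower bound.

\section{Reduction from $k$-median to Saturated Sequences}\label{sec:queue}

In this section and the next, we assume that all distances are at most $1$, that $W=1$, and that every weight is at least some $\omega>0$. We remove these assumptions in Appendix~\ref{app:final}. We also fix a tolerance $0<\eta\le 1/(5k)$.

\smallskip
\textbf{Caps.}
For a function $\alpha:X\to\R$, a facility $i$, and a client $j$, define
\[
g_{ij}:=\tfrac12\big(\alpha(i)+\alpha(j)-5d(i,j)\big)^+,\qquad \load(i):=\sum_{j\in C}w_jg_{ij}.
\]

\begin{definition}\label{def:caps}
We call $\alpha$ a \emph{cap function} for the price $f>0$ if:
\begin{enumerate}
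\item[(C1)] $\alpha$ is $1$-Lipschitz, i.e., $|\alpha(x)-\alpha(x')|\le d(x,x')$ for all $x,x'\in X$;
\item[(C2)] $\load(i)\le f+\eta$ for every $i\in F$;
\item[(C3)] every $x\in X$ has a \emph{witness} $i\in F$ with $\load(i)\ge f$ and $\alpha(x)=\alpha(i)+d(i,x)$.
\end{enumerate}
\end{definition}

A cap function is positive everywhere. Indeed, a witness $i$ has $g_{ij}>0$ for some $j$. Then $5d(i,j)<2\alpha(i)+d(i,j)$ by (C1), and so $\alpha(i)>0$.

The next lemma, proved in Appendix~\ref{app:caps}, says that cap functions exist and can be made to vary slowly with the price.

\begin{lemma}\label{lem:caps}
There are a step size $h\in(0,\eta]$, with $1/h$ polynomial in $1/\eta$ and $1/\omega$, and a cap function $\alpha^f$ for each price $f\in(0,4]$, such that $\|\alpha^f-\alpha^{f'}\|_\infty\le\eta$ whenever $|f-f'|\le h$. Each $\alpha^f$ can be computed in time polynomial in the input size and $1/\eta$.
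\end{lemma}

\textbf{Bids.}
Given a cap function $\alpha$ and a set of centers $Y$, let
\[
u_Y(x):=\min\{\alpha(x),\,d(x,Y)\}.
\]
This function is also $1$-Lipschitz. The bid of client $j$ for facility $z$, and the score of $z$, are
\begin{align*}
\bid_j(z\mid Y)&:=\Big(\min\Big\{u_Y(j)-d(j,z),\ \frac{u_Y(j)+\alpha(j)}2-2d(j,z)\Big\}\Big)^+,\\
\score(z\mid Y)&:=\sum_{j\in C}w_j\,\bid_j(z\mid Y).
\end{align*}
The following properties are immediate from the definition.
\begin{enumerate}
\item[(B1)] Removing centers from $Y$ does not decrease any bid.
\item[(B2)] Changing $\alpha$ by at most $\eta$ at every point changes each bid, and hence each score, by at most $\eta$.
\item[(B3)] $\big(u_Y(j)-2d(j,z)\big)^+\le\bid_j(z\mid Y)\le\big(u_Y(j)-d(j,z)\big)^+$. In particular, $\score(z\mid Y)=0$ for $z\in Y$.
\end{enumerate}

\begin{definition}
A sequence $Y=(z_1,\dots,z_m)$ of distinct facilities is \emph{$p$-paid} if $\score(z_\ell\mid\{z_1,\dots,z_{\ell-1}\})\ge p$ for all $\ell$. It is \emph{$f$-saturated} if $\score(z\mid Y)<f$ for all $z\in F$.
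\end{definition}

\textbf{Our algorithm.}
The algorithm maintains a queue $Y$. To \emph{fill} the queue, it repeatedly appends an arbitrary facility $z$ with $\score(z\mid Y)\ge f$, until no such facility exists. By (B3), this takes at most $|F|$ steps and creates no duplicates.

\begin{algorithm}[h]
\caption{Queue algorithm for $k$-median}\label{alg:queue}
$Y\gets$ the empty queue\;
\For{$f=h,2h,3h,\dots$}{
  Set $\alpha\gets\alpha^f$, and mark every center in $Y$ as \emph{old}\;
  Fill $Y$. If $|Y|\le k$, return $Y$\;
  \While{$Y$ contains an old center}{
    Delete the first center of $Y$ (it is unmarked if it is appended again)\;
    Fill $Y$. If $|Y|\le k$, return $Y$\;
  }
}
\end{algorithm}

We refer to each check of the condition $|Y|\le k$ as a \emph{test}. Appendix~\ref{app:final} shows that the algorithm returns before the price exceeds $4$.

\begin{lemma}\label{lem:queue}
At every test, $Y$ is $f$-saturated and $(f-2\eta)^+$-paid with respect to the current price and cap function. If the algorithm returns at any test other than the first, then $|Y|=k$.
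\end{lemma}

\begin{proof}
Saturation holds because the queue has just been filled. Old centers precede the others, and all of them are deleted before the price rises again. Hence every center in $Y$ was appended at the current price or the previous one. At that moment, its score given its predecessors was at least $f-h\ge f-\eta$. Since then, it can only have lost predecessors, and the cap function has changed by at most $\eta$. By (B1) and (B2), its score is still at least $f-2\eta$.

Between consecutive tests, at most one center is deleted. So if one test finds $|Y|>k$, the next finds $|Y|\ge k$.
\end{proof}

\section{Cost of a Saturated Sequence via Dual Fitting}\label{sec:dual}

In this section, we show that every sequence that is paid and saturated is a good solution, regardless of how it was built.

\begin{theorem}\label{thm:lagrange}
Let $\alpha$ be a cap function for the price $f$, and let $0\le p\le f$. If $Y$ is $p$-paid and $f$-saturated, then
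\[
\Cost(Y)+p\,|Y|\le\tfrac{12}5\LP+(f+\eta)k .
\]
\end{theorem}

We first show that saturation forces every point to be served within its cap.

\begin{lemma}\label{lem:promise}
If $Y$ is $f$-saturated, then $d(x,Y)<\alpha(x)$ for every $x\in X$.
\end{lemma}

\begin{proof}
By (C3) and the triangle inequality, it suffices to prove this for a facility $i$ with $\load(i)\ge f$. Suppose that $d(i,Y)\ge\alpha(i)$. Consider a client $j$ at distance $d$ from $i$. Then $u_Y(j)\ge u_Y(i)-d=\alpha(i)-d$. Using also $\alpha(j)\le\alpha(i)+d$, we get
\[
u_Y(j)-d\ge\alpha(i)-2d\ge\frac{\alpha(i)+\alpha(j)-5d}2,
\qquad
\frac{u_Y(j)+\alpha(j)}2-2d\ge\frac{\alpha(i)+\alpha(j)-5d}2 .
\]
Thus $\bid_j(i\mid Y)\ge g_{ij}$ for all $j$. So $\score(i\mid Y)\ge f$, which is a contradiction.
\end{proof}

\textbf{Two scalar inequalities.}
The weights in our analysis come from the function $\Lambda:[0,1]\to[\frac25,\frac7{10}]$ defined by
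\[
\Lambda(\tau):=\begin{cases}\dfrac7{10}&\text{if }\tau\le\dfrac7{13},\\[2ex]
\dfrac{4\tau}{5(3\tau-1)}&\text{if }\tau\ge\dfrac7{13}.\end{cases}
\]
It is continuous and non-increasing, with $\Lambda(\frac35)=\frac35$ and $\Lambda(1)=\frac25$. The next two lemmas handle clients that never pay and clients that do, respectively. All variables in them are nonnegative real numbers. The proofs are in Appendix~\ref{app:scalar}.

\begin{lemma}\label{lem:nonpayer}
Suppose that $\tau\le1$ and
\[
u\le a,\qquad u\le\tau+d,\qquad a\le 2g+5d-1,\qquad u\le B+2d .
\]
Then $u-\frac{12}5d\le\Lambda(\tau)\,g+\big(\frac75-2\Lambda(\tau)\big)B$.
\end{lemma}

\begin{lemma}\label{lem:payer}
Suppose that $\tau\le\sigma\le1$ and
\begin{gather*}
u\le a,\qquad u\le\sigma+d,\qquad a\le1+d,\qquad a\le2g+5d-1,\qquad b\ge\tau-d,\\
P\le u-b,\qquad P\le\frac{u+a}2-2b .
\end{gather*}
Then $b+P-\frac{12}5d\le\Lambda(\tau)\,g+\big(\Lambda(\tau)-\Lambda(\sigma)\big)P$.
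\end{lemma}

\textbf{Analysis.}
We now construct the dual solution.

\begin{proof}[Proof of Theorem~\ref{thm:lagrange}]
Write $Y=(z_1,\dots,z_m)$, $Y_\ell=\{z_1,\dots,z_\ell\}$, and $u_\ell=u_{Y_\ell}$. Then $u_0=\alpha$, and $u_m=d(\cdot,Y)$ by Lemma~\ref{lem:promise}. Since $Y$ is $p$-paid, we can scale down the bids for each center to obtain payments $P_{j\ell}$ with
\[
0\le P_{j\ell}\le\bid_j(z_\ell\mid Y_{\ell-1}),\qquad\sum_jw_jP_{j\ell}=p .
\]
Define $v_j:=d(j,Y)+\sum_\ell P_{j\ell}$, so that $\sum_jw_jv_j=\Cost(Y)+pm$. We will show that every facility $i$ satisfies
\begin{equation}\label{eq:feasible}
\sum_jw_j\big(v_j-\tfrac{12}5d(i,j)\big)^+\le f+\eta .
\end{equation}
This implies the theorem. Indeed, let $y$ be an optimal fractional solution, with assignments $x_{ij}\le y_i$. Then
\[
\sum_jw_jv_j=\sum_{i,j}w_jx_{ij}v_j
\le\tfrac{12}5\LP+\sum_iy_i\sum_jw_j\big(v_j-\tfrac{12}5d(i,j)\big)^+
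\le\tfrac{12}5\LP+(f+\eta)k .
\]

Fix a facility $i$, and let $\tau_\ell:=u_\ell(i)/\alpha(i)$ and $\lambda_\ell:=\Lambda(\tau_\ell)$. We have $1=\tau_0\ge\dots\ge\tau_m\ge0$, and so $\frac25=\lambda_0\le\dots\le\lambda_m\le\frac7{10}$. We claim that every client $j$ satisfies
\begin{equation}\label{eq:client}
v_j-\tfrac{12}5d(i,j)\;\le\;\lambda_m\,g_{ij}+\sum_{\ell=1}^m(\lambda_\ell-\lambda_{\ell-1})P_{j\ell}+\big(\tfrac75-2\lambda_m\big)\bid_j(i\mid Y).
\end{equation}
All terms on the right are nonnegative, and the coefficients sum to
\[
\lambda_m+\big(\lambda_m-\tfrac25\big)+\big(\tfrac75-2\lambda_m\big)=1 .
\]
Hence, by~\eqref{eq:client}, the left side of~\eqref{eq:feasible} is at most a convex combination of $\load(i)$, $p$, and $\score(i\mid Y)$. Each of these is at most $f+\eta$. So it remains to prove~\eqref{eq:client}.

Fix $j$, and measure all lengths in units of $\alpha(i)$. In these units, write $d=d(i,j)$, $a=\alpha(j)$, and $g=g_{ij}$. Then $a\le1+d$ by (C1), and $a\le2g+5d-1$ by the definition of $g_{ij}$. There are two cases.

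\emph{Case 1: all payments of $j$ are zero.} Then $v_j=u_m(j)$. Put $u=u_m(j)$ and $B=\bid_j(i\mid Y)$. We have $u\le a$ by definition, $u\le\tau_m+d$ because $u_m$ is $1$-Lipschitz, and $u\le B+2d$ by (B3). Lemma~\ref{lem:nonpayer} with $\tau=\tau_m$ gives~\eqref{eq:client}.

\emph{Case 2: $j$ makes its first positive payment to $z_\ell$.} Put $P=P_{j\ell}$, $u=u_{\ell-1}(j)$, and $b=d(j,z_\ell)$. Since $P>0$, the definition of the bid gives $P\le u-b$ and $P\le\frac{u+a}2-2b$. In particular, $u_\ell(j)=b$. By (B3), each later payment $P_{j\ell'}$ is at most $u_{\ell'-1}(j)-u_{\ell'}(j)$. These bounds telescope, and so
\[
v_j\le b+P .
\]
We also have $u\le a$, $u\le\tau_{\ell-1}+d$, and $\tau_\ell\le d(i,z_\ell)\le d+b$. Lemma~\ref{lem:payer} with $\sigma=\tau_{\ell-1}$ and $\tau=\tau_\ell$ gives
\[
v_j-\tfrac{12}5d\le\lambda_\ell\,g+(\lambda_\ell-\lambda_{\ell-1})P .
\]
This implies~\eqref{eq:client}, because $\lambda_\ell\le\lambda_m$.
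\end{proof}

Apply Theorem~\ref{thm:lagrange} to a queue of length exactly $k$ from Lemma~\ref{lem:queue}. The price cancels, and we are left with $\Cost(Y)\le\frac{12}5\LP+3k\eta$. This is the heart of Theorem~\ref{thm:main}; Appendix~\ref{app:final} completes the proof.

\section{Integral Solutions via Online Rounding}\label{sec:online}

Theorem~\ref{thm:main} gives a good solution for every choice of client weights. Running multiplicative weights over the clients turns it into one distribution that is good for all clients, which is Theorem~\ref{thm:rounding}. The details are in Appendix~\ref{app:rounding}.

\smallskip
\textbf{Unknown Metric Spaces.}
Theorem~\ref{thm:rounding}(a), applied to the points revealed so far, can replace the randomized rounding of~\cite{HGKP}. It lowers the rounding loss from $17$ to $29/5$. In their reduction, each round has total weight at most $k+1$. So with $\eps=1/\sqrt t$ in round $t$, the additive errors sum to $O(k\Delta\sqrt T)$, which their regret bound absorbs.

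\smallskip
\textbf{Known Metric Spaces.}
Let $(V,d)$ be a known metric space with $n$ points, minimum distance $1$, and diameter $\Delta$. The instances $V_1,\dots,V_T\subseteq V$ have more than $k$ points each. They come with normalizers $N_t\ge|V_t|-k$, and the whole sequence is fixed in advance. In round $t$, the algorithm chooses $k$ centers $Y_t$, learns $V_t$ and $N_t$, and incurs the loss $\rho_t(Y_t)$, where
\[
\rho_t(Y):=\frac1{N_t}\sum_{x\in V_t}d(x,Y).
\]
The loss of~\cite{HGKP} is the case where $N_t$ is the optimal cost $\OPT_t$ of $V_t$. If $\OPT_t$ is not supplied, using an estimate $N_t\in[\OPT_t,c\,\OPT_t]$ multiplies the bound below by at most $c$.

\begin{theorem}\label{thm:online}
There is a randomized algorithm, whose running time in round $t$ is polynomial in $t$ and the input size, such that for every set $Y^*$ of $k$ centers,
\[
\sum_{t=1}^T\E[\rho_t(Y_t)]\le\frac{12}5\sum_{t=1}^T\rho_t(Y^*)+O\big(k^2\Delta\sqrt{T\log n}\big).
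\]
\end{theorem}

\section{Closing Remarks}

We showed that the integrality gap of the natural LP for $k$-median is at most $12/5$, and that this bound can be approached in polynomial time. We do not determine the gap, which now lies in $[2,12/5]$. The greedy algorithm of~\cite{JMMSV} achieves the factor $2$ for the Lagrangian relaxation, but its analysis depends on the order of the centers and does not survive the deletion of one of them. A version of Theorem~\ref{thm:lagrange} with the factor $2$, for bids that vary continuously with the price and satisfy (B1), would settle the question. It would also be interesting to attain the factor $12/5$ for unrevealed points in polynomial time.

\appendix
\section*{Technical Appendices}

\section{Construction of the Cap Functions}\label{app:caps}

The conditions on a cap function describe an approximate fixed point of a non-expansive map. We damp this map slightly so that it becomes a contraction.

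\begin{proof}[Proof of Lemma~\ref{lem:caps}]
For $a\in\R^X$, $\phi\in(0,5]$, and $i\in F$, let $r_i(a,\phi)$ be the real number $r$ that solves
\[
\sum_{j\in C}w_j\big(r+a(j)-5d(i,j)\big)^+=2\phi .
\]
The left side is continuous in $r$, vanishes for very negative $r$, and has slope at least $\omega$ wherever it is positive. So the solution exists and is unique. Define
\[
\Gamma_\phi(a)(x):=\min_{i\in F}\big\{r_i(a,\phi)+d(i,x)\big\}.
\]
The function $\Gamma_\phi(a)$ is $1$-Lipschitz on $X$. The value $r_i(a,\phi)$ is non-increasing in $a$, and adding a constant to $a$ subtracts that constant from $r_i$. Therefore
\begin{equation}\label{eq:nonexp}
\|\Gamma_\phi(a)-\Gamma_{\phi'}(a')\|_\infty\le\|a-a'\|_\infty+\frac{2|\phi-\phi'|}{\omega}.
\end{equation}
Since $W=1$ and $d\le1$, we also have $r_i(0,\phi)\le2\phi+5$, and hence $\Gamma_\phi(0)\le16$.

\smallskip
\textbf{The fixed point.}
Let $\kappa=1-\eta/32$ and $\phi=f+\eta/2$. By~\eqref{eq:nonexp}, the map $a\mapsto\Gamma_\phi(\kappa a)$ is a $\kappa$-contraction. Let $\hat a$ be its fixed point. We claim that $0\le\hat a\le16$.

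Choose $i$ minimizing $r_i(\kappa\hat a,\phi)$. This minimum equals $\hat a(i)$, which is the smallest value of $\hat a$. Some client $j$ has a positive term in the equation defining $r_i$, so
\[
5d(i,j)<\hat a(i)+\kappa\hat a(j)\le(1+\kappa)\hat a(i)+d(i,j).
\]
Thus $\hat a>0$. By monotonicity, $\hat a=\Gamma_\phi(\kappa\hat a)\le\Gamma_\phi(0)\le16$.

\smallskip
\textbf{The cap function.}
Let $N=\lceil(32/\eta)\ln(64/\eta)\rceil$, so that $\kappa^N\le\eta/64$. Set $a^0=0$ and $a^{s+1}=\Gamma_\phi(\kappa a^s)$, and define $\alpha=\alpha^f:=a^N$. Write $a=\kappa a^{N-1}$ and $r_i=r_i(a,\phi)$, so that $\alpha=\Gamma_\phi(a)$. Since $\|a^s-\hat a\|_\infty\le16\kappa^s$, we get
\[
\|\alpha-a\|_\infty\le\|a^N-\hat a\|_\infty+(1-\kappa)\|\hat a\|_\infty+\kappa\|\hat a-a^{N-1}\|_\infty\le32\kappa^N+16(1-\kappa)\le\eta .
\]

Condition (C1) holds because $\alpha=\Gamma_\phi(a)$. For (C2), note that $\alpha(i)\le r_i$ and $\alpha(j)\le a(j)+\eta$. Hence $\load(i)\le\phi+\eta/2=f+\eta$.

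For (C3), let $i$ attain the minimum that defines $\alpha(x)$. Then $r_i=\alpha(x)-d(i,x)\le\alpha(i)\le r_i$, so $\alpha(i)=r_i$ and $\alpha(x)=\alpha(i)+d(i,x)$. Since $\alpha(j)\ge a(j)-\eta$, we get $\load(i)\ge\phi-\eta/2=f$.

\smallskip
\textbf{Dependence on the price.}
Applying~\eqref{eq:nonexp} $N$ times gives $\|\alpha^f-\alpha^{f'}\|_\infty\le2N|f-f'|/\omega$. So we may take $h=\eta\omega/(2N)$.

Each of the $N$ iterations solves $|F|$ piecewise linear equations in one variable. It multiplies a common denominator of all entries by an integer of polynomial length, which comes from $\kappa$ and at most $|F|$ partial sums of weights. Hence the running time is polynomial.
\end{proof}

\section{Detailed Proofs for the Dual Fitting}\label{app:scalar}

For $\lambda\in[\frac25,\frac7{10}]$, let
\[
\psi(\lambda):=\frac{5\lambda}{15\lambda-4}.
\]
This is the inverse of $\Lambda$ on $[\frac7{13},1]$. We will use the identities
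\begin{equation}\label{eq:psi}
\psi(\Lambda(\tau))=\max\big\{\tau,\tfrac7{13}\big\}\ge\tau,\qquad
\Big(\frac32\lambda-\frac25\Big)\psi(\lambda)=\frac\lambda2 .
\end{equation}

\subsection{Clients that never pay}

\begin{proof}[Proof of Lemma~\ref{lem:nonpayer}]
Let $\lambda=\Lambda(\tau)$. Combine the three inequalities
\[
u\le B+2d,\qquad u\le2g+5d-1,\qquad u\le\tau+d
\]
with weights $\frac75-2\lambda$, $\frac\lambda2$, and $\frac32\lambda-\frac25$. These weights are nonnegative and sum to $1$. The resulting coefficient of $d$ is
\[
\big(\tfrac{14}5-4\lambda\big)+\tfrac52\lambda+\big(\tfrac32\lambda-\tfrac25\big)=\tfrac{12}5 .
\]
Thus
\[
u\le\big(\tfrac75-2\lambda\big)B+\lambda g+\tfrac{12}5d+\Big[\big(\tfrac32\lambda-\tfrac25\big)\tau-\tfrac\lambda2\Big].
\]
The term in brackets is at most $0$ by~\eqref{eq:psi}.
\end{proof}

\subsection{Clients that pay}

\begin{proof}[Proof of Lemma~\ref{lem:payer}]
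Let $\lambda=\Lambda(\tau)$, $\mu=\Lambda(\sigma)$, and $\nu=\lambda-\mu$. Then $\frac25\le\mu\le\lambda\le\frac7{10}$ and $0\le\nu\le\frac3{10}$. We must show that
\begin{equation}\label{eq:goal}
b+(1-\nu)P\le\tfrac{12}5d+\lambda g .
\end{equation}

\textbf{Case 1: $\tau\ge3/5$.}
We use $P\le\frac{u+a}2-2b$, and then $u\le\sigma+d$ and $b\ge\tau-d$:
\[
b+(1-\nu)P\le\frac{1-\nu}2(u+a)-(1-2\nu)b\le\frac{1-\nu}2(\sigma+d)+\frac{1-\nu}2\,a-(1-2\nu)(\tau-d).
\]
The numbers $\frac25-\frac54\nu$ and $\frac1{10}+\frac34\nu$ are nonnegative and sum to $\frac{1-\nu}2$. So the two upper bounds on $a$ give
\[
\frac{1-\nu}2\,a\le\Big(\frac25-\frac54\nu\Big)(1+d)+\Big(\frac1{10}+\frac34\nu\Big)(2g+5d-1).
\]
After substitution, the coefficient of $d$ is
\[
\frac{1-\nu}2+(1-2\nu)+\Big(\frac25-\frac54\nu\Big)+\Big(\frac12+\frac{15}4\nu\Big)=\frac{12}5 .
\]
The coefficient of $g$ is $\frac15+\frac32\nu\le\frac25+\nu\le\lambda$. The constant term is $-H$, where
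\[
H:=\tau-\frac\sigma2-\frac3{10}+\nu\Big(2-2\tau+\frac\sigma2\Big),
\qquad
\nu=\frac4{15}\Big(\frac1{3\tau-1}-\frac1{3\sigma-1}\Big).
\]
It remains to show that $H\ge0$. Fix $\tau$, and view $H$ as a function of $\sigma\in[\tau,1]$. It equals an affine function of $\sigma$ minus
\[
\frac4{15}\cdot\frac{\frac{13}6-2\tau}{3\sigma-1},
\]
so it is concave. Hence it suffices to check the endpoints. At $\sigma=\tau$, we have $H=\frac\tau2-\frac3{10}\ge0$. At $\sigma=1$, we have
\[
H=\tau-\frac45+\frac{2(1-\tau)}{5(3\tau-1)}\Big(\frac52-2\tau\Big)=\frac{19\tau^2-26\tau+9}{5(3\tau-1)}>0,
\]
because $26^2<4\cdot19\cdot9$. This proves~\eqref{eq:goal}.

\smallskip
\textbf{Case 2: $\tau<3/5$.}
Now $\lambda\ge\frac35$. Let
\[
\theta:=\tfrac75-2\mu\in\big[0,\tfrac35\big],\qquad \zeta:=\theta-\nu=\tfrac75-\lambda-\mu\ge0 .
\]
Combine $P\le u-b$ with weight $1-\nu-\theta\ge0$, and $P\le\frac{u+a}2-2b$ with weight $\theta$. This gives
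\[
b+(1-\nu)P\le\Big(1-\nu-\frac\theta2\Big)u+\frac\theta2\,a-\zeta b\le\Big(1-\nu-\frac\lambda2\Big)u+\frac\lambda2\,a-\zeta b,
\]
where the second step uses $\theta\le\lambda$ and $u\le a$. The coefficient of $u$ is positive, so we may substitute $u\le\sigma+d$, $a\le2g+5d-1$, and $b\ge\tau-d$. The resulting coefficient of $g$ is $\lambda$, and that of $d$ is
\[
\Big(1-\nu-\frac\lambda2\Big)+\frac52\lambda+\zeta=\frac{12}5 .
\]
Since $\sigma\le\psi(\mu)$, the constant term is at most
\[
K(\mu):=\Big(1+\mu-\frac32\lambda\Big)\psi(\mu)-\frac\lambda2-\Big(\frac75-\lambda-\mu\Big)\tau .
\]
It remains to show that $K(\mu)\le0$ for $\mu\in[\frac25,\lambda]$, with $\tau$ and $\lambda$ fixed. The function $K$ equals an affine function of $\mu$ plus
\[
\frac4{45}\cdot\frac{\frac{19}{15}-\frac32\lambda}{\mu-\frac4{15}} .
\]
The numerator is positive because $\lambda\le\frac7{10}$. So $K$ is convex, and it again suffices to check the endpoints.

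At the left endpoint, $K(\frac25)=\frac75-2\lambda-(1-\lambda)\tau$. If $\tau\le\frac7{13}$, then $\lambda=\frac7{10}$ and this is at most $0$. Otherwise $\tau>\frac12$, and it is at most $\frac9{10}-\frac32\lambda\le0$.

At the right endpoint, note that $(\frac75-2\lambda)\tau=(\frac75-2\lambda)\psi(\lambda)$, since either $\lambda=\frac7{10}$ or $\tau=\psi(\lambda)$. Hence
\[
K(\lambda)=\Big(\frac32\lambda-\frac25\Big)\psi(\lambda)-\frac\lambda2=0
\]
by~\eqref{eq:psi}. This proves~\eqref{eq:goal}.
\end{proof}

\section{Final Bounds}\label{app:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first analyze Algorithm~\ref{alg:queue} under the assumptions of Section~\ref{sec:queue}. By Lemma~\ref{lem:queue} and Theorem~\ref{thm:lagrange}, at every test we have
\begin{equation}\label{eq:test}
\Cost(Y)+(f-2\eta)^+\,|Y|\le\tfrac{12}5\LP+(f+\eta)k .
\end{equation}
If $|Y|\ge k+1$, then~\eqref{eq:test} and $\LP\le1$ give $f\le\frac{12}5+(3k+2)\eta\le\frac{17}5$. Since $h\le\frac15$, the algorithm returns before the price exceeds $4$. It therefore uses at most $4/h$ prices, and performs at most $|F|+1$ fills at each.

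If it returns at the first test, then $f=h\le\eta$. Otherwise, $|Y|=k$ by Lemma~\ref{lem:queue}. In both cases,~\eqref{eq:test} gives
\[
\Cost(Y)\le\tfrac{12}5\LP+3k\eta .
\]

\textbf{General weights.}
The theorem is trivial if $W\Delta=0$. Otherwise, scale so that $W=\Delta=1$. Let $\eta=\eps/(7k)$, and run the algorithm with the weights $(1-\eta)w_j+\eta/|C|$, so that $\omega=\eta/|C|$. The change of weights alters the cost of every nonempty set of centers, and of every fractional solution, by at most $\eta$. So for the original weights,
\[
\Cost(Y)\le\tfrac{12}5(\LP+\eta)+3k\eta+\eta\le\tfrac{12}5\LP+\eps .
\]
The running time is polynomial in the input size and $1/\eps$.

\smallskip
\textbf{The integrality gap.}
There are finitely many sets of centers. Letting $\eps\to0$ shows that one of size at most $k$ has cost at most $\frac{12}5\LP$.

\smallskip
\textbf{Unit weights.}
Compute $U=\LP$. If $U=0$, then every client is a facility with $y_j\ge1$ in an optimal fractional solution, so $Y=C$ is feasible and has cost $0$. Otherwise, replace $d$ by the metric $\min\{d,3U\}$. This does not increase the LP value. Running the algorithm with accuracy $\eps/(3|C|)$ gives a set $Y$ whose cost in the new metric is at most $(\frac{12}5+\eps)U<3U$. In particular, no client's distance to $Y$ was truncated, so $Y$ has the same cost in the original metric.
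\end{proof}

\section{Details about the Rounding Algorithms}\label{app:rounding}

We use the standard guarantee of the Hedge algorithm (see, e.g.,~\cite{Hazan}).

\begin{fact}\label{fact:hedge}
There is an efficient deterministic online algorithm that outputs a probability vector $q_t\in\R^n$ before seeing a loss vector $c_t\in[-G,G]^n$, such that for every sequence of losses and every $T$,
\[
\sum_{t=1}^T\langle q_t,c_t\rangle\le\min_i\sum_{t=1}^Tc_t(i)+O\big(G\sqrt{T\log n}\big).
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
(a) Take $C=F=S$, and run Hedge over $S$. In iteration $s$, apply Theorem~\ref{thm:main} with the weights $q_s$ and accuracy $\min\{\eps,1\}/2$ to get a set $Y_s$. Give Hedge the loss vector
\[
c_s(x):=\tfrac{12}5D(y,x)-d(x,Y_s).
\]
Its entries are at most $3\Delta$ in absolute value. Since $y$ is a feasible fractional solution, $\langle q_s,c_s\rangle\ge-\eps\Delta/2$. By Fact~\ref{fact:hedge}, after $O(1+\eps^{-2}\log|S|)$ iterations, the average of $c_s(x)$ is at least $-\eps\Delta$ for every $x\in S$. So the uniform distribution over the sets $Y_s$ satisfies the first bound.

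For the second bound, we argue as in~\cite{HGKP}. Let $x'$ be the point of $S$ nearest to $x$. Then $d(x,x')\le D(y,x)$, and hence $D(y,x')\le2D(y,x)$. Therefore
\[
\E[d(x,Y)]\le d(x,x')+\tfrac{12}5D(y,x')+\eps\Delta\le\tfrac{29}5D(y,x)+\eps\Delta .
\]

(b) Call $\xi\in\R_{\ge0}^S$ a \emph{profile} if $|\xi_i-\xi_{i'}|\le d(i,i')\le\xi_i+\xi_{i'}$ for all $i,i'\in S$. The distances from any point of $\mathcal M$ to $S$ form a profile, and the desired inequality depends only on that profile.

Given finitely many profiles, add a client for each. Place client $\xi$ at distance $\xi_i$ from $i\in S$, and at distance $\min_i(\xi_i+\xi'_i)$ from each other client $\xi'$. After identifying points at distance zero, this is a metric. For every weighting of these clients, Theorem~\ref{thm:main} with $F=S$ gives a set of cost at most $\frac{12}5$ times the cost of $y$. By the minimax theorem, some distribution satisfies the desired inequality for all of these profiles.

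Each profile defines a closed subset of the compact set of distributions, and we have shown that any finitely many of these subsets intersect. So all of them have a common point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
Let $L_t(y)=\frac1{N_t}\sum_{x\in V_t}D(y,x)$. By LP duality,
\[
D(y,x)=\max_{0\le M\le\Delta}\Big\{M-\sum_{i\in V}y_i\big(M-d(i,x)\big)^+\Big\}.
\]
Also, $|V_t|/N_t\le|V_t|/(|V_t|-k)\le k+1$. So $L_t$ is convex, and has efficiently computable subgradients with entries in $[-(k+1)\Delta,0]$.

Run Hedge over $V$. Set $y_t=kq_t$, and let $c_t$ be such a subgradient of $L_t$ at $y_t$. Let $y^*$ be the indicator vector of $Y^*$, so that $L_t(y^*)=\rho_t(Y^*)$. By convexity and Fact~\ref{fact:hedge},
\[
\sum_t\big(L_t(y_t)-\rho_t(Y^*)\big)\le\sum_t\langle c_t,y_t-y^*\rangle=O\big(k^2\Delta\sqrt{T\log n}\big).
\]
Draw $Y_t$ using Theorem~\ref{thm:rounding}(a) with $S=V$, $y=y_t$, and $\eps=1/\sqrt t$, and pad it to $k$ centers. Then
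\[
\E[\rho_t(Y_t)]\le\tfrac{12}5L_t(y_t)+(k+1)\Delta/\sqrt t .
\]
Summing over $t$ completes the proof.
\end{proof}

\section{Lower Bounds}

For completeness, we recall the standard example (see, e.g.,~\cite{LS}) showing that the factor $12/5$ in Theorems~\ref{thm:main} and~\ref{thm:rounding} cannot be replaced by any constant below $2$.

Take a star with $k+1$ leaves and edges of length $1$. Every vertex is a facility, and every leaf is a client of weight $1$. The fractional solution that puts $1/k$ on the hub and $1-1/k$ on each leaf has total mass $k$ and cost $(k+1)/k$. An integral solution either omits the hub and serves some leaf at distance $2$, or opens the hub and serves at least two leaves at distance $1$. So the gap of this instance is at least $2k/(k+1)$.

\end{document}
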